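\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Finite length of holonomic modules]{Finite length of holonomic modules over quantized symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\Leaf}{\mathcal{L}}
\newcommand{\Weyl}{\mathbf{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\car}{\mathsf{c}}
\newcommand{\eu}{\mathsf{eu}}
\newcommand{\VA}{\operatorname{V}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Ann}{\operatorname{Ann}}
\newtheorem{Thm}{Theorem}[section]
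\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We prove that every filtered quantization of a conical symplectic singularity has finite length as a bimodule over itself. As a consequence, all holonomic modules and all Harish-Chandra bimodules have finite length, and the generalized Bernstein inequality holds for all finitely generated modules. The finiteness of the bimodule length is the hypothesis in Losev's theory of holonomic modules, and it was previously verified for special families. Our proof reduces the algebra modulo one large prime. It combines a formula for traces in terms of the Cartier operator with a $p$-adic slice construction.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The finite length problem}
A nonzero finitely generated module over a Weyl algebra has at least half the Gelfand-Kirillov dimension of the algebra, and the modules attaining this bound have finite length. Losev \cite{L1} extended both statements to filtered algebras whose associated graded has finitely many symplectic leaves. His extension is conditional: the algebra must have finite length as a bimodule over itself.

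The difficulty is that multiplicities only count composition factors of maximal dimension. A priori, nothing prevents the powers of an ideal of finite codimension from decreasing forever. This is what happens to the powers of the maximal Poisson ideal at the vertex of a Kleinian singularity. We show that it never happens in a quantization of a conical symplectic singularity.

\subsection{Algebras of interest}
A {\it conical symplectic singularity} is a normal affine variety $X=\Spec A$ with the following structure. The algebra $A=\bigoplus_{i\geqslant0}A_i$ is graded, $A_0=\C$, and $A$ has a Poisson bracket of degree $-d<0$. The bracket comes from a symplectic form on $X^{reg}$ that extends to a regular $2$-form on a resolution \cite{Be}. A {\it quantization} of $X$ is a filtered algebra $\A$ with $[\A_{\leqslant i},\A_{\leqslant j}]\subset\A_{\leqslant i+j-d}$ and $\gr\A=A$ as graded Poisson algebras.

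The associated variety $\VA(M)$ of a finitely generated $\A$-module $M$ is the support of $\gr M$ for a good filtration. As in \cite{L1}, $M$ is {\it holonomic} if $\VA(M)$ meets each symplectic leaf in an isotropic subvariety. A bimodule over two quantizations of $X$ is {\it Harish-Chandra} if it has a good filtration whose associated graded is a finitely generated $A$-module, the two actions of $A$ being equal.

\subsection{Main results}
\begin{Thm}\label{Thm:main}
Let $\A$ be any quantization of any conical symplectic singularity $X$.
\begin{enumerate}
\item The $\A$-bimodule $\A$ has finite length.
\item Every holonomic $\A$-module has finite length. So does every Harish-Chandra bimodule over two quantizations of $X$.
\item Every finitely generated $\A$-module $M$ satisfies $2\dim\VA(M)\geqslant\dim\VA(\A/\Ann M)$, with equality if $M$ is holonomic.
\end{enumerate}
\end{Thm}

We deduce this from the following statement, applied to all slices of $X$.

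\begin{Thm}\label{Thm:cofinite}
The algebra $\A$ has a smallest two-sided ideal of finite codimension. Thus the finite dimensional $\A$-modules are the modules over a single finite dimensional algebra.
\end{Thm}

Part (1) of Theorem \ref{Thm:main} was proved in \cite[Theorem 1.3]{L1} when $X$ has a symplectic resolution, for linear quantum Hamiltonian reductions, and for rational Cherednik algebras. Each case has its own argument. In \cite[Section 6.1]{L2} the argument for resolutions is carried over to $\mathbb{Q}$-factorial terminalizations. The input it needs is the simplicity of the quantized terminalization. This is \cite[Conjecture 3.1]{L2}, proved there for quotient singularities, which settles the case of symplectic reflection algebras. The passage from (1) to (2) and (3) is due to Losev.

We do not prove the simplicity conjecture, and we do not treat the algebras of \cite{L1} whose associated graded is not a symplectic singularity. We use the recent proof by Xu and Zhuang \cite{XZ} of Kaledin's conjecture that symplectic singularities are locally conical.

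\subsection{Idea of the proof}
Suppose that $I$ has finite codimension and its powers do not stabilize. Modulo a fixed large prime $p$, the quotients $\A/I^j$ produce a family of modules over a leaf of some dimension $2m>0$. A generic simple module $V$ of the family has dimension $p^mr$.

We compute traces on $V$ by the Cartier operator of the leaf. Since the normalized leaf closure is $F$-regular, some $a\in I$ has trace equal to a nonzero constant times $r$. This trace must vanish, so $p$ divides $r$. On the other hand, the family comes from characteristic $0$. Using a $p$-adic slice and induction on $\dim X$, we deduce a bound on $r$ that is independent of $p$.

Several ingredients have predecessors. The relation between $F$-regularity and ideals in rings of differential operators goes back to Smith and Van den Bergh \cite{SV}. Quantizations with large center in characteristic $p$ were studied by Bezrukavnikov and Kaledin \cite{BK}. The bracket on the center defined by a lift appears in \cite{BKK}, and its leading term was computed by Tikaradze \cite{Ti}. Our slice is a $p$-adic version of the decomposition of completions used in \cite{L1}, and Lemma \ref{Lem:dim} is akin to the Bernstein inequality of Ardakov and Wadsley \cite{AW}.

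Section \ref{S_slices} treats slices over $\C$ and reduces Theorem \ref{Thm:main} to Theorem \ref{Thm:cofinite}. Section \ref{S_p} contains the results in characteristic $p$, and Section \ref{S_padic} constructs $p$-adic slices. Theorem \ref{Thm:cofinite} is proved in Section \ref{S_proof}.

\section{Completions and slices}\label{S_slices}
\subsection{Known results}
We use the following facts.
\begin{itemize}
\item[(a)] $X$ has finitely many leaves, and the normalization of each leaf closure has symplectic singularities \cite[Theorems 2.3, 2.5]{Ka}. Such singularities are canonical and Gorenstein \cite{Be}. The leaves have finite algebraic fundamental groups \cite{Na}.
\item[(b)] The formal neighborhood of any point of $X$ is Poisson isomorphic to that of the vertex of a conical symplectic singularity. See \cite[Theorem 1.2]{XZ} and, for compatibility with the forms, the discussion following it.
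\item[(c)] $\A$ has finitely many finite dimensional simple modules \cite{ES}.
\end{itemize}

\begin{Lem}\label{Lem:forms}
For $j>0$, there are no nonzero $j$-forms of weight $\leqslant0$ on $X^{reg}$.
\end{Lem}
\begin{proof}
Such a form extends to every resolution \cite{GKKP}. Take an equivariant resolution of the weighted blow-up of the vertex on which the strict transform $D$ of $\Proj A$ is smooth. Near the generic point of $D$ it is $D\times\mathbb{A}^1$, with $\C^\times$ acting on the second factor. So a form of weight $\leqslant0$ is determined by its restriction to $D$.

The canonical module of $A$ is generated in positive degree, so $H^j(\Proj A,\Str)=0$. The variety $\Proj A$ has rational singularities by \cite{Bo}. Hence $H^j(D,\Str)=0$, and $H^0(D,\Omega^j)=0$ by Hodge symmetry.
\end{proof}

\subsection{Decomposition}
A subscript $\hbar$ denotes the Rees construction, with $\deg\hbar=1$, and $\wedge_x$ denotes completion at $x$. Let $x$ lie in a leaf $\Leaf$ of dimension $2m$. Multiplying the gradings by positive integers, we may assume that the bracket on the cone provided by (b) also has degree $-d$. The next result is a version of \cite[Section 2.4]{L2}.

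\begin{Prop}\label{Prop:slice}
There is a $\C[[\hbar]]$-algebra isomorphism $\A_\hbar^{\wedge_x}\cong(\A'_\hbar)^{\wedge_0}$, where $\A'=\Weyl\otimes\underline{\A}$ and
\begin{itemize}
\item $\Weyl$ is the Weyl algebra on generators $\xi_1,\ldots,\xi_{2m}$ of positive degrees, with $[\xi_{2i-1},\xi_{2i}]=1$ and $\deg\xi_{2i-1}+\deg\xi_{2i}=d$;
\item $\underline{\A}$ quantizes a conical symplectic singularity $\underline{X}$ of dimension $\dim X-2m$, whose bracket vanishes at the vertex and nowhere else.
\end{itemize}
For each two-sided ideal $J\subset\A$, the isomorphism takes $J_\hbar^{\wedge_x}$ to $(\Weyl\otimes\underline{J})_\hbar^{\wedge_0}$ for a two-sided ideal $\underline{J}\subset\underline{\A}$.
\end{Prop}
\begin{proof}
Write $A^{\wedge_x}=(A')^{\wedge_0}$ as in (b). The Euler derivations of $A$ and $A'$ differ by a Poisson derivation. Its homogeneous components correspond to closed $1$-forms, which have positive weight by Lemma \ref{Lem:forms} and so are exact. Hence the difference is $\{h,\cdot\}$ for some $h\in A^{\wedge_x}$.

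Let $\eu$ be the Euler derivation of $\A_\hbar$ and $\hat h$ a lift of $h$. The derivation $E=\eu-\hbar^{-d}\ad\hat h$ lifts the Euler derivation of $A'$, and $E\hbar=\hbar$. The algebra $\A_\hbar^{\wedge_x}$ is the product of the generalized eigenspaces of $E$. Their direct sum is the Rees algebra of a quantization $\A'$ of $A'$. The ideal $J_\hbar^{\wedge_x}$ is closed, $\hbar$-saturated and $E$-stable, so it comes from an ideal of $\A'$.

If the bracket of $A'$ is nonzero at the vertex, there are homogeneous elements with bracket $1$. Their lifts have commutator $1$, and their adjoint actions lower the filtration. So they generate a tensor factor of the filtered algebra $\A'$. Repeating this $m$ times gives $\A'=\Weyl\otimes\underline{\A}$. All ideals of this algebra have the form $\Weyl\otimes\underline{J}$.
\end{proof}

\subsection{Degeneration to the slice}\label{SS_B}
Let $G^j\subset\A_\hbar$ be the preimage of the part of degree $\geqslant j$ in $(\A'_\hbar)^{\wedge_0}$, so that $\gr_G\A_\hbar=\A'_\hbar$. Set $\B=\sum_j\hbar^{-j}G^j\subset\A[\hbar^{\pm1}]$. Then
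$$\B[\hbar^{-1}]=\A[\hbar^{\pm1}],\qquad\B/\hbar\B=\Weyl\otimes\underline{\A}.$$
Let $\g^j$ be the image of $G^j$ in $A$. We have $\{\g^i,\g^j\}\subset\g^{i+j-d}$, and the associated graded Poisson algebra is $A'=\C[\xi_1,\ldots,\xi_{2m}]\otimes\C[\underline{X}]$. Moreover:
\begin{itemize}
\item[$(*)$] Lifts $f_i\in\g^{\deg\xi_i}$ of the $\xi_i$ restrict to local coordinates on $\Leaf$ at $x$. Elements of $\g^j$ restrict to series in the $f_i$ of weight $\geqslant j$.
\end{itemize}

All of this is defined over a finitely generated subring $R\subset\C$. Indeed, choose elements $y_i\in G^{w_i}$, $w_i>0$, which together with $\hbar$ generate both $\A_\hbar$ and $\gr_G\A_\hbar$. Since $G^l\subset(G^1)^j$ for $l\gg j$, the space $G^j$ is spanned by the monomials of weight $\geqslant j$. Each of the finitely many relations of $\A'_\hbar$ lifts to a relation in $\A_\hbar$ with additional terms of higher weight. Let $R$ contain all their coefficients, and define $G_R^j$ by monomials. Then $\A'_{\hbar,R}\to\gr_G\A_{\hbar,R}$ is onto. It is injective because it is so over $\C$.

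After localizing $R$ the graded pieces are free, so $G^j$ and $\B$ commute with base change. Property $(*)$ is a condition on finitely many Taylor coefficients of the $y_i$, so it is preserved as well.

\subsection{Theorem \ref{Thm:cofinite} implies Theorem \ref{Thm:main}}
Let $J_1\supset J_2\supset\cdots$ be two-sided ideals. The sets $Y_i=\bigcup_{j>i}\VA(J_i/J_j)$ are closed unions of leaves and decrease with $i$. Discarding some terms, we may assume that they all equal $Y$.

Suppose that $Y\neq\varnothing$, and pick $x$ in a leaf that is open in $Y$. By Proposition \ref{Prop:slice}, all $\underline{J}_1/\underline{J}_j$ are finite dimensional. So $\underline{J}_j\supset\underline{I}\,\underline{J}_1$, where $\underline{I}$ is the smallest ideal of finite codimension in $\underline{\A}$. As $\underline{J}_1/\underline{I}\,\underline{J}_1$ is finite dimensional, the $\underline{J}_j$ stabilize. Then $x\notin Y_i$ for large $i$, a contradiction. So the chain stabilizes. Since $\A$ is Noetherian, (1) follows.

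By \cite[Theorems 1.1(2), 1.2(2)]{L1}, statement (1) and the finiteness of the algebraic fundamental groups of the leaves imply (3) and the first claim of (2). A Harish-Chandra $\A_1$-$\A_2$-bimodule is a holonomic module over $\A_1\otimes\A_2^{opp}$, which again quantizes a conical symplectic singularity. This gives the second claim of (2). \qed

\section{Reduction to characteristic $p$}\label{S_p}
\subsection{Setting}
Let $I\subset\A$ be the intersection of the annihilators of the finite dimensional simple modules. By (c) it has finite codimension. Choose a finitely generated ring $R_0\subset\C$ over which $\A$, $I$, the leaves and the normalizations of their closures are defined.

In each leaf $\Leaf$ of positive dimension, choose a point $x_\Leaf$ that is generic over $R_0$, and apply Section \ref{S_slices} to it. One rescaling of the grading serves all leaves. Let $R\supset R_0$ be a finitely generated ring of definition for the resulting data. After localizing, $R_0$ is smooth over $\Z$, $R$ is smooth over $R_0$, and the maps $x_\Leaf:\Spec R\to\Leaf_{R_0}$ are flat.

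Let $p$ be a large prime. Let $k$ be the algebraic closure of the residue field of a minimal prime over $pR$, and $k_0\subset k$ the algebraic closure of the image of $R_0$. The points $x_\Leaf\in\Leaf(k)$ are generic over $k_0$. By smoothness, $R\to k$ lifts to a map from $R$ to the Witt vectors $W=W(k)$ that takes $R_0$ to $W_0=W(k_0)$. This map is {\it injective}: its kernel is a prime strictly contained in a prime of height one.

Subscripts denote base change. For large $p$, the variety $X_k$ is normal, the leaves stay irreducible and symplectic, and Lemma \ref{Lem:forms} holds over $k$. The same applies to the slices.

\subsection{The Cartier operator}
Let $C$ denote the Cartier operator. For a leaf $\Leaf$ of dimension $2m>0$ with symplectic form $\omega$, define $\car$ by $C(g\omega^m)=\car(g)\omega^m$, and put
$$N=md(p-1).$$

\begin{Lem}\label{Lem:Cartier}
For large $p$ there is $f\in A_{k_0}$ of degree $N$ with $\car(f|_\Leaf)=1$. In particular, $X_k$ is Frobenius split.
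\end{Lem}
\begin{proof}
Let $\tilde A$ be the normalization of $\C[\overline{\Leaf}]$, and let $c\neq0$ be a homogeneous element of the conductor. By (a), the pair $(\Spec\tilde A,\epsilon\operatorname{div}c)$ is klt for small rational $\epsilon>0$. By \cite[Corollary 3.4]{Ta}, its reductions at general closed points of $\Spec R_0$ are strongly $F$-regular.

On such a reduction $\car^e$ generates the module of $p^{-e}$-linear maps. So for some $e\geqslant1$ and $l\geqslant\epsilon(p^e-1)$, the ideal $\car^e(c^l\tilde A)$ does not vanish at the vertex. If $p>2/\epsilon$, then $l\geqslant p^{e-1}$, and $\car^e(c^l\tilde A)\subset\car(c\tilde A)$. The form $\omega^m$ has weight $md$, so $\car$ is nonzero on the degree $N$ part of $c\tilde A$ and maps it to constants. This is an open condition on $\Spec R_0/p$, so it holds over $k_0$.
\end{proof}

\subsection{The center}
Let $B$ be a ring without $p$-torsion. If $a\in B$ is central modulo $p$, we put $\{a,b\}=[a,b]/p$. This induces a Poisson bracket on the center of $B/pB$. In particular, $\A_W$ gives a bracket on the center $Z$ of $\A_k$.

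\begin{Prop}\label{Prop:center}
We have $\gr Z=\{f^p\mid f\in A_k\}$. The bracket on $Z$ has degree $\leqslant-pd$. If $z,z'\in Z$ have symbols $f^p,g^p$, then the corresponding symbol of $\{z,z'\}$ is $-\{f,g\}^p$.
\end{Prop}
\begin{proof}
The Poisson center of $A_k$ consists of the $p$-th powers, which gives one inclusion. Write $H_g=\{g,\cdot\}$. A derivation $\delta$ of $\A_k$ of degree $\leqslant w$ has a symbol $\bar\delta$. It defines a closed $1$-form $\alpha_\delta$ of weight $w+d$ on $X_k^{reg}$ by $\alpha_\delta(H_g)=\bar\delta(g)$.

{\it Step 1.} Let $f$ have degree $j$. An {\it approximation of order $e$} for $f$ is an element $z=a^p-b$ such that $a\in\A_{\leqslant j}$ lifts $f$, $b\in\A_{\leqslant pj-(p-1)d}$, and $\ad z$ has degree $\leqslant pj-d-e$. Since $\ad(a^p)=(\ad a)^p$, the element $a^p$ has order $(p-1)d$.

If $z$ has order $>(p-1)d$, the symbol $h$ of $b$ satisfies $H_h=H_f^p$. Also $\delta(a^p)=(\ad a)^{p-1}\delta(a)$. So $\delta(z)$ has degree $\leqslant pj-(p-1)d+w$, with symbol
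\begin{equation}\label{eq:symbol}
H_f^{p-1}\big(\alpha_\delta(H_f)\big)-\alpha_\delta(H_f^p)=-\big((C\alpha_\delta)(H_f)\big)^p.
\end{equation}
The equality is Cartier's formula for $C$.

{\it Step 2.} Suppose that every homogeneous $f$ has an approximation $z_f$ of order $e\geqslant(p-1)d$. We claim that the form $\alpha_f=\alpha_{\ad z_f}$, of weight $pj-e$, is exact. If $p\nmid e$, contract it with the Euler field.

Now let $e=pe'$. Since $p>d$, we have $e>(p-1)d$ and $e'\geqslant d$. By (\ref{eq:symbol}), the symbol of $[z_f,z_g]$ is $-\beta(f,g)^p$, where $\beta(f,g)=(C\alpha_f)(H_g)$. So $\beta$ is skew-symmetric. It is a derivation in $g$, hence a bivector of degree $-d-e'$. The corresponding $2$-form has weight $d-e'\leqslant0$, so $\beta=0$ by Lemma \ref{Lem:forms}. Thus $C\alpha_f=0$ and $\alpha_f$ is locally exact. It is exact because $X_k^{reg}$ is Frobenius split.

If $\alpha_f=dh$, adding a lift of $h$ to $z_f$ gives an approximation of order $e+1$. Approximations of large order are central. This determines $\gr Z$.

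{\it Step 3.} Lift a central approximation $z=a^p-b$ to $\tilde a^p-\tilde b\in\A_W$. We have
$$[\tilde a^p,y]=\sum_{i\geqslant1}\binom{p}{i}(\ad\tilde a)^i(y)\,\tilde a^{p-i}.$$
So the derivation $\delta=\{\tilde a^p-\tilde b,\cdot\}$ of $\A_k$ has degree $\leqslant pj-d$ and symbol $f^{p-1}H_f$. Then $\alpha_\delta=-f^{p-1}df$ and $C\alpha_\delta=-df$. Now (\ref{eq:symbol}) gives the formula for the bracket.
\end{proof}

The proposition also holds over $k_0$, where we denote the center by $Z_0$. It applies to $\underline{\A}_k$ and $\A'_k$ too. Let $Z'$ be the center of $\A'_k$. Fix a leaf $\Leaf$ of dimension $2m>0$, put $x=x_\Leaf$, and let $Z_\B=\sum_j\hbar^{-j}(Z_\hbar\cap G^j)$, a central subalgebra of $\B_k$.

\begin{Lem}\label{Lem:ZB}
We have $\gr_GZ_\hbar=Z'_\hbar$, so $Z_\B$ maps onto $Z'$. The algebra $Z_\B$ is finitely generated, and $\B_k$ is a finite $Z_\B$-module.
\end{Lem}
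\begin{proof}
Let $\phi\in A'_k$ have degree $w$. We show by induction on $w$ that some element of $Z_\hbar\cap G^{pw}$ has class $\phi^p$ modulo $\hbar$. Lift $\phi$ to $y\in G^w$, and choose $z\in Z_\hbar$ congruent to $y^p$ modulo $\hbar$.

Suppose that $z\in G^l\setminus G^{l+1}$ with $l<pw$. The class of $z$ is central and divisible by $\hbar$. So it equals $\hbar^iz'$, where $i>0$ and $z'$ is congruent modulo $\hbar$ to the $p$-th power of a nonzero element of degree $<w$. By induction we can subtract an element of $\hbar^iZ_\hbar$ from $z$ so that $(l,i)$ increases lexicographically. After finitely many steps $z\in G^{pw}$, as required.

Let $\m=Z_\hbar\cap G^1$. The algebra $\A_{\hbar,k}$ is finite over $Z_\hbar$, and $\A_{\hbar,k}/\m\A_{\hbar,k}$ is local. So $G^l\subset\m^j\A_{\hbar,k}$ for $l\gg j$, and the Artin-Rees lemma gives $Z_\hbar\cap G^l\subset\m^j$ for $l\gg j$. Now the argument of Section \ref{SS_B} shows that $Z_\hbar\cap G^j$ is spanned by the monomials of weight $\geqslant j$ in finitely many elements. It also shows that $G^j=\sum_i(Z_\hbar\cap G^{j-l_i})b_i$ for finitely many $b_i\in G^{l_i}$. The finiteness claims follow.
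\end{proof}

\subsection{Points at infinity}
Choose $\eta_i\in Z_\hbar\cap G^{p\deg\xi_i}$ with class $\xi_i^p$, and set $\zeta_i=\hbar^{-p\deg\xi_i}\eta_i\in Z_\B$. Let $F$ be an algebraic closure of $k((\hbar))$, with valuation ring $\Str_F$ and $\val\hbar=1$. A $k_0$-homomorphism $\chi:Z_0\to F$ extends $k[\hbar^{\pm1}]$-linearly to $Z[\hbar^{\pm1}]$. We call $\chi$ {\it adapted to $\Leaf$} if
$$\chi(Z_\B)\subset\Str_F,\qquad\chi(\zeta_1)=\cdots=\chi(\zeta_{2m})=0.$$

\begin{Lem}\label{Lem:infinity}
Let $Y\subset\Spec Z_0$ be an irreducible closed subvariety at whose generic point the bracket has rank $2m$. Then $\dim Y\leqslant2m$.

Suppose that $\dim Y=2m>0$, and let $\tau\in\overline{k_0(Y)}$ be integral over $k_0[Y]$. Then there is a $k_0$-embedding $\chi:\overline{k_0(Y)}\to F$ adapted to some leaf of dimension $2m$, such that $\chi$ is an isolated point of $\{\zeta_1=\cdots=\zeta_{2m}=0\}$ in $Y_F$. If $\tau\notin k_0$, we can arrange that $\chi(\tau)\notin\Str_F$.
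\end{Lem}
\begin{proof}
Give $k_0[Y]$ the quotient filtration, and let $\mathcal{N}$ be the normalization of its Rees algebra in $k_0(Y)(\tau,\hbar)$. It is nonnegatively graded, with $k_0$ in degree $0$. Each component $D$ of $\{\hbar=0\}\subset\Spec\mathcal{N}$ has dimension $\dim Y$. It maps finitely to $\Spec\gr Z_0$, which is homeomorphic to $X_{k_0}$. By Proposition \ref{Prop:center}, its image lies in the union of the leaves of dimension $\leqslant2m$. This proves the first claim.

Let $\dim Y=2m$. The element $\tau\in\mathcal{N}[\hbar^{-1}]$ has degree $0$. If $\tau\notin k_0$, it has a pole along some $D$, and we choose that $D$. Otherwise we choose any $D$. The image of $D$ is the closure of a leaf $\Leaf$ of dimension $2m$. Pick $x'\in D(k)$ over $x=x_\Leaf$. It is generic over $k_0$.

By $(*)$, the equations $\eta_i=0$ cut out $x$ as an isolated point of $\Leaf$. So near $x'$ they define a curve in $\Spec\mathcal{N}_k$ with no component in $\{\hbar=0\}$. The same holds near $x$ in the spectrum of the Rees algebra of $k[Y]$, which gives the claim about an isolated point. A branch of the curve defines a $k_0[\hbar]$-homomorphism $\chi:\mathcal{N}\to\Str_F$ reducing to $x'$. Its kernel is strictly contained in the ideal of $D$, hence is zero. So $\chi$ extends to an embedding of $\overline{k_0(Y)}$, and a pole of $\tau$ along $D$ gives $\chi(\tau)\notin\Str_F$.

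It remains to show that $\chi(Z_\B)\subset\Str_F$. Let $\mu\in(0,1]$ be the largest number such that $\val\chi(Z_\hbar\cap G^j)\geqslant\mu j$ for all $j$. By the proof of Lemma \ref{Lem:ZB}, $\mu$ is attained on one of finitely many generators. Taking leading coefficients, we get a point of $\Spec Z'_\hbar$ other than the vertex.

If $\mu<1$, this point lies on $\{\hbar=0\}$, so it defines a point of $\mathbb{A}^{2m}\times\underline{X}_k$. The $\xi_i$ vanish there. The bracket $\hbar^{-pd}\{\cdot,\cdot\}$ on $Z_\hbar$ is compatible with $G$ and has rank $2m$ at $\chi$. So the bracket has rank $\leqslant2m$ at this point, by Proposition \ref{Prop:center}. Only the vertex has both properties. Hence $\mu=1$.
\end{proof}

\subsection{Traces}
\begin{Prop}\label{Prop:trace}
Let $V$ be a simple $\A_F$-module whose central character is adapted to $\Leaf$. Then $\dim V=p^mr$ for an integer $r$. There is $\gamma\in k^\times$ such that every $a\in(\A_k)_{\leqslant N}$, with symbol $f$ in degree $N$, satisfies
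$$\tr_V(a)\in\Str_F,\qquad\tr_V(a)\equiv\gamma\,r\,\car(f|_\Leaf)(x)^p$$
modulo the maximal ideal of $\Str_F$.
\end{Prop}
\begin{proof}
The module $V$ is defined over a finite extension of $k((\hbar))$. By Lemma \ref{Lem:ZB} it has a $\B_k$-stable lattice. The reduction of the lattice is a module over $\Weyl_k\otimes\underline{\A}_k$ killed by all $\xi_i^p$. So it is the tensor product of the standard $p^m$-dimensional $\Weyl_k$-module and an $\underline{\A}_k$-module of some dimension $r$. The trace of $\phi=\prod_i\xi_i^{p-1}$ on it is $(-1)^mr$. Note that $\deg\phi=N$.

Call a linear functional on $A_k$ a {\it Poisson trace} if it kills all brackets. In $A'_k$, the brackets with the $\xi_i$ span the components of degree $<N$. Together with $\phi$ they span the component of degree $N$. Therefore:
\begin{itemize}
\item a Poisson trace that kills $\g^N$ is zero;
\item a Poisson trace that kills $\g^{N+1}$ is determined by its value on a lift of $\phi$.
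\end{itemize}

The lattice shows that $\val\tr_V(G^j)\geqslant j$. Let $\nu$ be the minimal valuation of $\tr_V$ on $\A_{\hbar,k}$. The leading coefficient of $\tr_V$ in order $\nu$ is a nonzero Poisson trace on $A_k$, and it kills $\g^j$ for $j>\nu$. So $\nu\geqslant N$. Hence the residue of $\hbar^{-N}\tr_V$ is a Poisson trace that kills $\g^{N+1}$ and equals $(-1)^mr$ on a lift of $\phi$.

The functional $f\mapsto\car(f|_\Leaf)(x)^p$ is a Poisson trace too, since the forms $\{f,g\}\omega^m$ are exact. Up to a nonzero factor, it is the coefficient of $\prod_if_i^{p-1}$ in $f\omega^m/(df_1\wedge\cdots\wedge df_{2m})$. By $(*)$, it kills $\g^{N+1}$ and is nonzero on a lift of $\phi$. So the two functionals are proportional as stated. Apply this to $\hbar^Na\in\A_{\hbar,k}$.
\end{proof}

\section{$p$-adic slices}\label{S_padic}
In this section $p\geqslant5$, and algebras are taken over the Witt vectors of an algebraically closed field. An algebra $B$ is {\it admissible} if it is $p$-adically complete, has no $p$-torsion, and $\bar B=B/pB$ is finite over a Noetherian central subalgebra. Such an algebra is Noetherian, and its quotients without $p$-torsion are admissible. If $a$ is central modulo $p$, then $a^{p^e}$ is central modulo $p^t$ for $e\geqslant t$.

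\subsection{Polynomial identities}
\begin{Lem}\label{Lem:PI}
Let $B$ be admissible and satisfy a standard polynomial identity. If $y,z\in B$ are central modulo $p$, then $u=\{y,z\}$ is nilpotent modulo $p$.
\end{Lem}
\begin{proof}
Suppose not. The element $u$ is central modulo $p$. Replacing $B$ by $\varprojlim_t(B/p^t)[u^{-p^t}]$, we may assume that $u$ is invertible and $B\neq0$. Next replace $B$ by its image in a simple quotient of $B[1/p]$. By Kaplansky's theorem, $\Pi(y)=0$ for a monic polynomial $\Pi$ over the center of $B[1/p]$.

Put $\delta=\{y,\cdot\}$. Left multiplication by $y$ equals right multiplication by $y$ plus $p\delta$. So for $j\geqslant1$,
$$\frac1p\big[\Pi^{(j-1)}(y),z\big]=u\,\Pi^{(j)}(y)+\sum_{l\geqslant2}\frac{p^{l-1}}{l!}\,\delta^l(z)\,\Pi^{(j+l-1)}(y).$$
Let $j$ be the smallest index for which the $p$-adic order of $\Pi^{(j)}(y)$ is minimal. This order is finite, so $j\geqslant1$. The term $u\,\Pi^{(j)}(y)$ has this order, while the left side and all other terms have larger order. This is a contradiction.
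\end{proof}

\subsection{The slice algebra}
\begin{Prop}\label{Prop:padic}
Let $B$ be admissible, and let $y,z\in B$ be central modulo $p$. Assume that $y,z$ is a regular sequence on $\bar B$ and that $u=\{y,z\}$ is invertible. Write $\langle a\rangle$ for the class of $a$ in $S(B)=B/(By+zB)$. Then $S(B)$ is an admissible algebra under a product $\star$ with the following properties.
\begin{enumerate}
\item $\langle a\rangle\star\langle b\rangle\equiv\langle ab-p\{a,z\}u^{-1}\{y,b\}\rangle$ modulo $p^2$. In particular, $S(B)/p=\bar B/(y,z)$.
\item If $b$ commutes with $y$, then $\langle a\rangle\star\langle b\rangle=\langle ab\rangle$.
\item The product is functorial in the triple $(B,y,z)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Put $M=B/By$ and $S=M/zM$. By regularity both are complete and have no $p$-torsion. Write $z^{[j]}=z^j/j!$ and $\delta=\{\cdot,z\}$. For $b\in B$,
\begin{equation}\label{eq:PD}
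b\,z^{[j]}=\sum_{i=0}^j\frac{p^i}{i!}\,z^{[j-i]}\delta^i(b).
\end{equation}
So the subgroups $\Phi^l=\sum_{j+2s\geqslant l}p^sz^{[j]}M$ of $M[1/p]$, where $j,s\geqslant0$, are $B$-submodules. Let $\hat M=\varprojlim\Phi^0/\Phi^l$. After a choice of a section $S\to M$, expansion in powers of $z$ gives
$$\hat M\cong\prod_jz^{[j]}S,\qquad\Phi^l/\Phi^{l+1}\cong\bigoplus_{j+2s=l}p^sz^{[j]}(S/p).$$
Let $\pi:\hat M\to S$ be the constant term. It does not depend on the section.

The operator $\partial=y/p$ preserves $M$, where it acts by $\{y,\cdot\}$. Apply (\ref{eq:PD}) to $b=y$, and note that $p^{i-1}/i!$ has $p$-adic order at least $3(i-1)/4$. We see that $\partial\Phi^l\subset\Phi^{l-1}$. On the associated graded, $\partial$ acts by $z^{[j]}c\mapsto z^{[j-1]}uc$ and kills the terms with $j=0$. So $\pi$ maps $\ker\partial\subset\hat M$ bijectively to $S$. Denote the inverse by $c\mapsto v_c$.

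Since $yv_c=0$, there is a $B$-linear map $M\to\hat M$ with $1\mapsto v_c$. As $z^{[j]}\Phi^l\subset\Phi^{l+j}$, it extends uniquely to a filtered endomorphism of $\hat M$. Every filtered $B$-linear endomorphism arises in this way. So $S$ is identified with the opposite of the algebra of these endomorphisms, and the product is
$$\langle a\rangle\star c=\pi(av_c).$$
This proves (3). If $b$ commutes with $y$, then $v_{\langle b\rangle}=b$, which gives (2). In general $v_{\langle b\rangle}=b+zb_1+z^{[2]}b_2+\cdots$ with $\langle ub_1\rangle\equiv-\langle\{y,b\}\rangle$ modulo $p$. Now (\ref{eq:PD}) gives (1).
\end{proof}

\begin{Lem}\label{Lem:dim}
Let $Q\neq0$ be admissible over $W(F')$. Assume that $\bar Q$ is a finite Cohen-Macaulay module of dimension $n$ over a complete local Noetherian central $F'$-subalgebra with residue field $F'$. If there are $2m$ central elements of $\bar Q$ whose matrix of brackets is invertible, then $n\geqslant2m$.
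\end{Lem}
\begin{proof}
We use induction on $m$, and let $m>0$. Passing to a direct factor, assume that the center of $\bar Q$ is local, with maximal ideal $\m$. The bracket gives a skew form of rank $\geqslant2m$ on $\m/\m^2$. Choose general $y,z\in\m$ and lift them to $Q$. Then $\{y,z\}$ is invertible, and the first $\min(n,2)$ of these elements form a regular sequence.

If $n\leqslant1$, then $Q$ or $Q/Qy$ is a nonzero $Q$-module that is free of finite rank over $W(F')$. The image of $Q$ in its endomorphism algebra contradicts Lemma \ref{Lem:PI}. So $n\geqslant2$, and $S(Q)/p$ is Cohen-Macaulay of dimension $n-2$. By Proposition \ref{Prop:padic}(1), passing to $S(Q)$ does not change the skew form on the orthogonal complement of $y,z$. So $n-2\geqslant2m-2$.
\end{proof}

\section{Proof of Theorem \ref{Thm:cofinite}}\label{S_proof}
We use induction on $\dim X$, the case of a point being trivial. By the inductive assumption, there is $N_0$ such that the finite dimensional quotients of the slice algebras $\underline{\A}$ at all the points $x_\Leaf$ have dimension $\leqslant N_0$. Choose $p$ as in Section \ref{S_p}, with $p>N_0$, and so large that $\gr I_{k_0}$ contains all elements of degree $\geqslant p-1$.

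Because $R\to W$ is injective, the bound $N_0$ holds over $W[1/p]$. Indeed, a finite dimensional quotient is defined over a finitely generated extension of the fraction field of $R$, and this extension embeds in $\C$.

Every ideal of finite codimension contains a power of $I$. So it suffices to show that $\dim\A/I^j$ is bounded. Assume that it is not.

\medskip
{\it Step 1: a family of modules.} Let $Q_j$ be the quotient of $\A_{W_0}/I_{W_0}^j$ by its $p$-torsion. It is free of rank $\dim\A/I^j$. Set $\hat Q=\varprojlim Q_j$. This algebra has no $p$-torsion, and $I_{W_0}$ maps to its Jacobson radical.

Choose $u_1,\ldots,u_s\in Z_0\cap I_{k_0}$ such that $\A_{k_0}$ is finite over $k_0[u]$, and lift them to $\A_{W_0}$. Then $\hat Q/p$ is a finite module over $P=k_0[[u]]$, and it is infinite dimensional. Let $\q$ be a minimal prime of its support with $n=\dim P/\q>0$. Let $F'$ be an algebraically closed field containing $P/\q$, and let $c_i\in F'$ be the image of $u_i$.

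We now pass to the point $c$. For $e\geqslant t$, the ring $\hat Q/p^t$ is a finite algebra over $P_{t,e}=(W_0/p^t)[[u^{p^e}]]$. The Frobenius lift $u_i\mapsto u_i^p$ provides a lift $W_0[[u]]\to W(F')$ of $P\to F'$, sending $u_i$ to the Teichm\"uller element $[c_i]$. Put
$$Q'=\varprojlim_{t,e}\ (\hat Q/p^t)\otimes_{P_{t,e}}W(F')/p^t.$$
For fixed $t$, the limit over $e$ is the base change of $\hat Q/p^t$ along the Taylor expansion map
$$P_{t,t}\longrightarrow(W(F')/p^t)[[u^{p^t}-[c]^{p^t}]].$$
This map is flat. It suffices to check this modulo $p$. There, by the Jacobian criterion, regular parameters at the prime below $\q$ go to part of a regular system of parameters.

Thus $Q'$ is admissible, $\A_{W(F')}$ has dense image in it, and $Q'/p=(\hat Q/p)\otimes_PF'[[u-c]]$. Since $(\hat Q/p)_\q$ has finite length over $P_\q$, the module $Q'/p$ is Cohen-Macaulay of dimension $n$.

Let $Q$ be a nonzero direct factor of $Q'$ on whose simple modules $Z_0$ acts by a single character $\chi:Z_0\to F'$. Let $Y\subset\Spec Z_0$ be the closure of $\chi$. The factor $\bar Q$ comes from one local factor of the Artinian ring generated by $Z_0$ and $P_\q$ in $(\hat Q/p)_\q$. So $\ker\chi$ is nilpotent in $\bar Q$. In other words, $\bar Q$ is supported on $Y_{F'}$, and $n\leqslant\dim Y$.

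Let $2m$ be the rank of the bracket at $\chi$. Lemmas \ref{Lem:dim} and \ref{Lem:infinity} give $2m\leqslant n\leqslant\dim Y\leqslant2m$. Hence
$$n=\dim Y=2m>0.$$
Let $V$ be a simple $\bar Q$-module. It is a simple $\A_{F'}$-module with central character $\chi$, so it is defined over $\overline{k_0(Y)}$.

\medskip
{\it Step 2: $p^{m+1}$ divides $\dim V$.} Let $a\in\A_{k_0}$ have degree $\leqslant N=md(p-1)$. Then $\tau=\tr_V(a)$ is integral over $k_0[Y]$. If $\tau\notin k_0$, Lemma \ref{Lem:infinity} gives an adapted embedding under which $\tau\notin\Str_F$. This contradicts Proposition \ref{Prop:trace}. So $\tr_V(a)\in k_0$.

Suppose in addition that $a\in I_{k_0}$. Then $a$ lies in the radical of $\hat Q/p$, so it satisfies a monic equation with lower coefficients in the maximal ideal of $P$. Its eigenvalues on $V$ lie in the Jacobson radical of the integral closure of $P/\q$ in $F'$, and so does their sum. Hence $\tr_V(a)=0$.

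Now fix an embedding $\overline{k_0(Y)}\to F$ as in Lemma \ref{Lem:infinity}, adapted to a leaf $\Leaf$ of dimension $2m$. Write $\dim V=p^mr$. The element $f$ of Lemma \ref{Lem:Cartier} is the symbol of some $a\in I_{k_0}$. Proposition \ref{Prop:trace} gives $0=\gamma r$ in $k$. So $p\mid r$.

\medskip
{\it Step 3: passing to slices.} Enlarge $F'$ so that it contains $F$, compatibly with the two embeddings of $\overline{k_0(Y)}$. Step 1 applies to the larger field. Let $\B$ and $\zeta_i$ be attached to $x_\Leaf$. Sending $\hbar$ to $[\hbar]$, we get a homomorphism $\B_W\to Q$.

It extends to the $(p,\hbar)$-adic completion $B$ of $\B_W$. To see this, let $v_1=\hbar,v_2,\ldots$ be lifts of generators of $Z_\B$. Their values at $\chi$ lie in the valuation ring $\Str$ of a finite extension of $k((\hbar))$. In a finite length quotient of $Q$ killed by $p^t$, we have $v_i^{p^e}=[\chi(v_i)]^{p^e}$ for large $e$. So the map to this quotient factors through $(\B_W/p^t)\otimes_{W[v^{p^e}]}W_t(\Str)$. This ring is finite over $W_t(\Str)$, hence $\hbar$-adically complete. The resulting extensions are compatible by continuity.

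Lift each $\zeta_i$ to an element of $\B_W$ congruent to $\xi_i^p$ modulo $\hbar$. We apply Proposition \ref{Prop:padic} successively to the pairs $(\zeta_1,\zeta_2),\ldots,(\zeta_{2m-1},\zeta_{2m})$ in three algebras.
\begin{itemize}
\item In $B/\hbar B$, the $p$-adic completion of $\Weyl_W\otimes\underline{\A}_W$, the sequence is regular. By Proposition \ref{Prop:padic}(2), the bracket of each pair remains $-1$ modulo $p$.
\item In $B$ the hypotheses follow, because $\hbar$ is central, lies in the radical, and is regular on $\bar B$.
\item In $Q$ the brackets are invertible by functoriality. By Lemma \ref{Lem:infinity}, the $\zeta_i$ form a system of parameters on $\bar Q$. As $\bar Q$ is Cohen-Macaulay, they form a regular sequence.
\end{itemize}
Denote the resulting algebras by $S_0$, $S$ and $S_Q$. We have $S/\hbar S=S_0$, and there is a homomorphism $S\to S_Q$. The algebra $S_Q$ is free of finite rank over $W(F')$ and acts on $V$. By Proposition \ref{Prop:padic}(1),(2), there is a homomorphism $\underline{\A}_W\to S_0$, and
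$$S_0/p=\operatorname{Mat}_{p^m}(k)\otimes\underline{\A}_k.$$
So $S_0$ is generated by $p^{2m}$ elements as a right module over the $p$-adic completion of $\underline{\A}_W$.

\medskip
{\it Step 4: $r^2\leqslant N_0$.} Let $T$ be the image of $S$ in $S_Q$. It is admissible and satisfies a standard identity. It has no $\hbar$-torsion, since $[\hbar]$ is invertible in $W(F')$.

By Lemma \ref{Lem:ZB}, central elements of $\underline{\A}_k$ lift to central elements of $S/p$. By Lemma \ref{Lem:PI}, their brackets are nilpotent in $T/(p,\hbar)$. These brackets generate an ideal of finite codimension in $\underline{\A}_k$, by Proposition \ref{Prop:center} and because the bracket of $\underline{X}_k$ vanishes only at the vertex. So $T/(p,\hbar)$ is finite dimensional, and $T$ is a finite $W[[\hbar]]$-module.

Let $\rho$ be the rank of this module. Both $p$ and $\hbar$ act injectively on $T$. Localizing at the primes $(\hbar)$ and $(p)$ of $W[[\hbar]]$, we get
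$$\dim_{W[1/p]}(T/\hbar)[1/p]=\rho=\dim_{k((\hbar))}(T/p)[\hbar^{-1}].$$
The algebra on the left is generated by $p^{2m}$ elements as a module over a finite dimensional quotient of $\underline{\A}_{W[1/p]}$. So $\rho\leqslant p^{2m}N_0$. The algebra on the right acts on $V$, and its image spans $\operatorname{End}(V)$ over $F'$, because the image of $\B_k$ does. So $\rho\geqslant(\dim V)^2=p^{2m}r^2$.

Thus $1\leqslant r^2\leqslant N_0<p$, while $p\mid r$ by Step 2. This contradiction proves Theorem \ref{Thm:cofinite}, and with it Theorem \ref{Thm:main}. \qed

\begin{thebibliography}{GKKP}
\bibitem[AW]{AW} K. Ardakov, S. Wadsley, {\it On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).
\bibitem[Be]{Be} A. Beauville, {\it Symplectic singularities}, Invent. Math. 139 (2000).
\bibitem[BKK]{BKK} A. Belov-Kanel, M. Kontsevich, {\it Automorphisms of the Weyl algebra}, Lett. Math. Phys. 74 (2005).
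\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, {\it Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Bo]{Bo} J.-F. Boutot, {\it Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987).
\bibitem[ES]{ES} P. Etingof, T. Schedler, {\it Poisson traces and $D$-modules on Poisson varieties}, with an appendix by I. Losev, Geom. Funct. Anal. 20 (2010).
\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, {\it Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[Ka]{Ka} D. Kaledin, {\it Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[L1]{L1} I. Losev, {\it Bernstein inequality and holonomic modules}, with a joint appendix with P. Etingof, Adv. Math. 308 (2017); arXiv:1501.01260.
\bibitem[L2]{L2} I. Losev, {\it Derived equivalences for symplectic reflection algebras}, Int. Math. Res. Not. (2021); arXiv:1704.05144.
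\bibitem[Na]{Na} Y. Namikawa, {\it Fundamental groups of symplectic singularities}, Adv. Stud. Pure Math. 74 (2017).
\bibitem[SV]{SV} K. Smith, M. Van den Bergh, {\it Simplicity of rings of differential operators in prime characteristic}, Proc. London Math. Soc. 75 (1997).
\bibitem[Ta]{Ta} S. Takagi, {\it An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. 13 (2004).
\bibitem[Ti]{Ti} A. Tikaradze, {\it Derivations of quantizations in characteristic $p$}, arXiv:1604.01124.
\bibitem[XZ]{XZ} C. Xu, Z. Zhuang, {\it Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H. Guenancia, arXiv:2606.02401.
\end{thebibliography}
\end{document}
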